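\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Stab}{Stab}
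\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}
\newcommand{\twomat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\stwomat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title{Washington's theorem for modular forms at $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be $2$ or $3$ and let $\ell\neq p$ be any prime. We prove that the normalized central $L$-values of a weight two newform, twisted by the characters of $p$-power conductor, are units at $\ell$ with finitely many exceptions. This is the analogue of Washington's theorem on class numbers in cyclotomic towers. It implies that the $\ell$-primary Selmer groups of an elliptic curve stabilize in $\QQ(\mu_{p^\infty})$ when $\ell\geq 5$ is a good prime with surjective residual representation. The main step, valid for all $p$, is that the modular symbols with one large denominator $p^n$ generate the integral homology of a modular curve. For $p\geq 5$ we obtain the nonvanishing statement only up to a tame twist.
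\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper is about the divisibility of twisted modular $L$-values by a fixed prime $\ell$, when the twist runs over the characters whose conductor is a power of another prime $p$. The model is a theorem of Washington \cite{Washington}, reproved by Sinnott \cite{Sinnott}: the numbers $\frac12L(0,\chi)$ are units at $\ell$ for all but finitely many odd $\chi$ of $p$-power conductor, and the $\ell$-part of the class number of $\QQ(\mu_{p^n})$ is bounded as $n$ grows. We prove the corresponding statement for modular forms when $p=2$ or $3$. We begin with the history of the question and a description of the results.

Rohrlich \cite{Rohrlich1} showed that for a newform $f$ of weight two, only finitely many of the values $L(f,\chi,1)$ with $\chi$ of $p$-power conductor are zero. It is a long-standing problem to prove the same thing modulo $\ell$. For an elliptic curve, this is what is needed to control the $\ell$-part of the Tate--Shafarevich group in the cyclotomic $\ZZ_p$-extension. In anticyclotomic towers there are theorems of this kind due to Vatsal \cite{Vatsal}, Hida \cite{Hida} and Finis \cite{Finis}. There the $L$-values are sums over special points, and the proofs use the distribution of those points.

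In the cyclotomic tower the $L$-values are sums of modular symbols $\{\infty,a/p^n\}$, and one must understand the homology classes of these long paths modulo $\ell$ for each single $n$. Stevens \cite{Stevens} and Ash--Stevens \cite{AshStevens} produced twists that are nonzero modulo $\ell$, but with conductors that range over infinitely many primes. Lee--Sun \cite{LeeSun} proved equidistribution of modular symbols modulo $\ell$ on average over the denominator. The closest earlier work is that of Kim--Sun \cite{KimSun}. They proposed to attack the problem by showing that symbols with $p$-power denominators generate the homology, and they obtained nonvanishing modulo $\ell$ for some characters of $p$-power conductor. We know of no earlier result that covers all but finitely many characters, for any $p$, except at Eisenstein primes $\ell$, where a congruence can reduce the question to Washington's theorem.

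Fix a valuation $v$ on $\overline\QQ\subset\CC$ above $\ell$. For a primitive character $\chi$ with $\chi(-1)=\pm1$ put
\[
\cL(f,\chi)=\frac{\tau(\bar\chi)L(f,\chi,1)}{\Omega^\pm},
\]
where the periods $\Omega^\pm$ are normalized at $v$ by the integral homology of $X_1(N)$, as in Definition \ref{d:periods}.

\begin{thm}\label{t:main}
Let $f\in S_2(\Gamma_1(N))$ be a newform, let $p\in\{2,3\}$, and let $\ell\neq p$ be a prime. Then $v(\cL(f,\chi))=0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{thm}

There is no hypothesis on the residual representation, and both $p$ and $\ell$ may divide $N$. Together with Kato's Euler system, Theorem \ref{t:main} gives the following.

\begin{thm}\label{t:selmer}
Let $E/\QQ$ be an elliptic curve and let $p\in\{2,3\}$. Let $\ell\geq5$ be a prime of good reduction such that $\Gal(\overline\QQ/\QQ)\to\Aut(E[\ell])$ is surjective. Then the restriction map
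\[
\Sel_{\ell^\infty}(E/\QQ(\mu_{p^n}))\to\Sel_{\ell^\infty}(E/\QQ(\mu_{p^{n+1}}))
\]
is an isomorphism for all large $n$. The same holds for the $\ell$-primary parts of the Tate--Shafarevich groups.
\end{thm}

If $E$ has no complex multiplication, then all but finitely many $\ell$ satisfy these hypotheses \cite{Serre72}. Both theorems rest on a topological statement which holds for every $p$.

\begin{thm}\label{t:homology}
Let $p$ be a prime and let $M,Q\geq1$. For all large $n$ and every $a_0\in\ZZ$, the subgroup of $H_1(X(M),\mathrm{cusps};\ZZ)$ generated by the paths from $a/p^n$ to $a'/p^n$, where $a\equiv a'\equiv a_0\pmod Q$, contains $H_1(X(M),\ZZ)$.
\end{thm}

Section \ref{s:symbols} sets up modular symbols with arbitrary coefficients. In Section \ref{s:boundary} we show that a symbol which is constant on $\ZZ[1/p]$ has no periods. Section \ref{s:single} proves Theorem \ref{t:homology}. The idea is to look only at numerators that are $p$-adically very close to a fixed integer $w$. At such numerators, the single denominator $p^n$ reproduces the values of a second symbol at all small powers of $p$. If the first symbol vanishes, then the second has no periods. This gives the first symbol a symmetry with denominator $w$, and a symbol with nonzero periods has no such symmetry.

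In Section \ref{s:lvalues} we deduce Theorem \ref{t:main}, in the more precise form of Theorem \ref{t:lvalues}. We also show that for a set of primes $\ell$ of density one, every nonzero $L$-value in the tower is a unit. Section \ref{s:selmer} contains the proof of Theorem \ref{t:selmer}. Section \ref{s:further} treats higher weight and explains what remains to be done for larger $p$.

\begin{rmk}
For $p\geq5$ we do not solve the problem completely. Suppose that $\ell\nmid p(p-1)/2$. Theorem \ref{t:lvalues} shows that for each $\chi$ of large $p$-power conductor there is an even character $\omega$ modulo $p$ such that $\cL(f,\omega\chi)$ is a unit, but it does not let us choose $\omega$.
\end{rmk}

\subsection{Notation and conventions}
\begin{enumerate}
\item[---] $\GL_2(\QQ)$ acts on $\PP^1(\QQ)$ by fractional linear transformations.
\item[---] $T_x=\stwomat1x01$, $U_x=\stwomat10x1$ and $D_x=\stwomat x001$.
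\item[---] $\Gamma(M)$ is the principal congruence subgroup of level $M$ in $\SL_2(\ZZ)$, and $\Gamma_1(M)$ is the group generated by $\Gamma(M)$ and $T_1$.
\item[---] $e(z)=e^{2\pi iz}$, and $\tau(\chi)$ is the Gauss sum of a primitive character $\chi$.
\item[---] If $f=\sum a_ne(nz)$, then $L(f,\chi,s)=\sum a_n\chi(n)n^{-s}$.
\item[---] $\bp=4$ if $p=2$, and $\bp=p$ otherwise.
\end{enumerate}

\section{Modular symbols}\label{s:symbols}
Let $A$ be an abelian group.

\begin{dfn}
A \emph{symbol of level $M$} is a function $\phi\colon\PP^1(\QQ)\to A$ such that for each $\gamma\in\Gamma(M)$, the \emph{period}
\[
\per_\phi(\gamma)=\phi(\gamma r)-\phi(r)
\]
is independent of $r$. It is a \emph{boundary symbol} if it is invariant under $\Gamma(M')$ for some $M'\geq1$.
\end{dfn}

The map $\per_\phi\colon\Gamma(M)\to A$ is a homomorphism. For $g\in\GL_2(\QQ)$, the group $g^{-1}\Gamma(M)g$ contains a principal congruence subgroup. Hence $\phi\mapsto\phi\circ g$ preserves the group of all symbols and the subgroup of boundary symbols. We write $[\phi]$ for the class of $\phi$ modulo boundary symbols, and $\Stab[\phi]$ for its stabilizer in $\GL_2(\QQ)$. Constant functions are boundary symbols, so $\Gamma(M)\subseteq\Stab[\phi]$ if $\phi$ has level $M$.

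\begin{ex}\label{ex:universal}
Let $\cH(M)$ be the group of $\Gamma(M)$-coinvariants of the divisors of degree zero on $\PP^1(\QQ)$, and let $\{r,s\}$ be the class of $(s)-(r)$. Then $r\mapsto\{\infty,r\}$ is a symbol of level $M$. It is universal, in the sense that each symbol $\phi$ of level $M$ defines a homomorphism $\{r,s\}\mapsto\phi(s)-\phi(r)$ on $\cH(M)$. The divisors of degree zero are generated by the $\SL_2(\ZZ)$-translates of $(\infty)-(0)$, by Manin's continued fraction argument \cite{Manin1}. Thus $\cH(M)$ is finitely generated.
\end{ex}

\begin{lem}\label{l:moves}
Let $\phi$ be a symbol of level $M$.
\begin{enumerate}
\item For integers $u,c,t$ with $(u,c)\neq(0,0)$,
\[
\phi\left(\frac uc\right)=\phi\left(\frac{u+Mtc}{c}\right)=\phi\left(\frac{u}{c+Mtu}\right).
\]
\item If $\phi$ is a boundary symbol, then it is invariant under $\Gamma(M)$.
\end{enumerate}
\end{lem}
\begin{proof}
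An element of $\Gamma(M)$ that fixes a point of $\PP^1(\QQ)$ has period zero. Taking $T_{Mt}$ and $U_{Mt}$ gives (1). If $M\mid M'$, then the theorem of Fricke and Wohlfahrt \cite{Wohlfahrt} says that $\Gamma(M)$ is generated, modulo $\pm1$, by $\Gamma(M')$ and the $\SL_2(\ZZ)$-conjugates of $T_M$. This gives (2).
\end{proof}

We also use the standard description of cusps \cite[Proposition 3.8.3]{DiamondShurman}. Let $(u,c)$ and $(u',c')$ be pairs of coprime integers. If they are congruent modulo $M$, then $u/c$ and $u'/c'$ are equivalent under $\Gamma(M)$. If $c\equiv c'\pmod M$ and $u\equiv u'\pmod{\gcd(c,M)}$, then they are equivalent under $\Gamma_1(M)$.

\section{Recognizing boundary symbols}\label{s:boundary}
We shall use the two moves of Lemma \ref{l:moves}(1) to make the denominator of a cusp a power of $p$. Short division chains built from Dirichlet's theorem go back to work on the congruence subgroup problem \cite{BMS}, \cite{Serre70}; see \cite{Vsemirnov} for the ring $\ZZ[1/p]$. Here $p$ is allowed to divide the level, and all the moves must lie in $\Gamma(M)$, so we give a complete argument.

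Recall that if $r$ is an odd prime and $\ord_r(x-1)=t\geq1$, then the powers of $x$ represent every integer congruent to $1$ modulo $r^t$, modulo any power of $r$.

\begin{prop}\label{p:chain}
Let $p$ be a prime, let $H\geq1$, and let $\phi$ be a symbol. Suppose that
\begin{equation}\label{eq:hyp}
\phi(u/p^{Hi})=\phi(-1/p^{Hi})
\end{equation}
for all $i\geq1$ and all integers $u\equiv-1\pmod H$. Then $\phi$ is a boundary symbol.
\end{prop}
\begin{proof}
After enlarging the level $M$ of $\phi$, we may assume that $4H\mid M$ and that $M=p^eM_0$, where $e$ is a positive multiple of $H$, $M_0>1$ and $p\nmid M_0$. We will show that
\begin{equation}\label{eq:goal}
\phi(u/c)=\phi(-1/p^e)
\end{equation}
for all coprime pairs $(u,c)\equiv(-1,p^e)\pmod{M^2}$. This implies that $\per_\phi$ vanishes on $\Gamma(M^2)$, as required. Note that $c\neq0$. By adding a multiple of $M^2c$ to $u$ we may assume that $u<0$.

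\emph{Two auxiliary primes.} Since $u$ is prime to $Mc$, the conditions
\[
\lambda\equiv1\pmod M,\qquad p^e\lambda\equiv c\pmod u
\]
define an invertible class modulo $Mu$. By Dirichlet's theorem this class contains integers $\lambda$ of either sign such that $|\lambda|$ is a prime larger than $M|u|$. As $\lambda\equiv1\pmod4$ and $u<0$, quadratic reciprocity gives
\[
\leg{u}{|\lambda|}=\operatorname{sgn}(\lambda)\leg{\lambda}{|u|}.
\]
The Jacobi symbol on the right depends only on the class of $\lambda$. We may therefore choose $\lambda$ so that $u$ is a square modulo $\lambda$.

Let $d$ be the order of $(\ZZ/Mu\ZZ)^\times$. Both $d$ and $M$ are prime to $\lambda$. By Dirichlet's theorem again, there is a prime $r$ with
\[
r\equiv-1\pmod{M^2d},\qquad r\equiv u\pmod\lambda,\qquad r^{|\lambda|-1}\not\equiv1\pmod{\lambda^2}.
\]
Then $r$ is odd, $r\nmid M$, and both $r$ and $(r-1)/2$ are congruent to $-1$ modulo $d$. Moreover $\leg\lambda r=\leg r{|\lambda|}=1$, so that $\lambda^{(r-1)/2}\equiv1\pmod r$.

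Choose a positive multiple $h$ of $H$ with $p^h\equiv1\pmod{M_0r}$, and put $t=\ord_r(p^h-1)$. Choose $k\geq1$ with
\[
k\equiv1\pmod d,\qquad k\equiv0\pmod{r^t(r-1)/2}.
\]
Then $\lambda^k\equiv\lambda\pmod{Mu}$ and $\lambda^k\equiv1\pmod{r^t}$.

\emph{First move.} Put $c_1=p^e\lambda^k$. Then $c_1\equiv c\pmod{Mu}$, so $\phi(u/c)=\phi(u/c_1)$.

\emph{Second move.} The powers of $r^{|\lambda|-1}$ represent all classes modulo $\lambda^k$ that are congruent to $1$ modulo $\lambda$. Hence there is $j\geq0$ such that
\[
u_1=r^{1+j(|\lambda|-1)}\equiv u\pmod{\lambda^k}.
\]
The exponent is odd, so $u_1\equiv-1\equiv u\pmod{M^2}$. As $Mc_1$ divides $M^2\lambda^k$, we have $u_1\equiv u\pmod{Mc_1}$. Therefore $\phi(u/c_1)=\phi(u_1/c_1)$.

\emph{Third move.} Since $u_1$ is a power of $r$ and $\lambda^k\equiv1\pmod{r^t}$, there is $i\geq0$ with $p^{hi}\equiv\lambda^k\pmod{u_1}$. Put $c_2=p^{e+hi}$. Then $c_2\equiv c_1\pmod{u_1}$ and $c_2\equiv p^e\equiv c_1\pmod M$. Therefore $\phi(u_1/c_1)=\phi(u_1/c_2)$.

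Now $\phi(u_1/c_2)=\phi(-1/c_2)$ by \eqref{eq:hyp}, and $\phi(-1/c_2)=\phi(-1/p^e)$ because $c_2\equiv p^e\pmod M$. This proves \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{c:constant}
Let $B\geq1$. A symbol that is constant on $B\ZZ[1/p]$ is a boundary symbol.
\end{cor}
\begin{proof}
Apply Proposition \ref{p:chain} to $\phi\circ D_B$ with $H=1$.
\end{proof}

The next corollary is a form of Ihara's lemma, cf. \cite{Ribet}, which allows any coefficients and any level.

\begin{cor}\label{c:ihara}
Let $q>1$ be a prime power, and let $x,y\in\QQ$ satisfy $xy=1-1/q$. If $T_x$ and $U_y$ lie in $\Stab[\phi]$, then $\phi$ is a boundary symbol.
\end{cor}
\begin{proof}
The identity
\[
T_x^{-q}U_y^{-1}T_xU_y^{q}=\twomat q00{1/q}
\]
shows that $\beta(r)=\phi(q^2r)-\phi(r)$ is a boundary symbol. Choose a level $M$ for $\phi$ such that $q\mid M$ and $\beta$ is invariant under $\Gamma(M)$. Let $u\equiv-1\pmod M$. For each $j\geq0$, the cusps $u/q^{2j}$ and $-1/q^{2j}$ are equivalent under $\Gamma(M)$. Also $\phi(u)=\phi(-1)$ by Lemma \ref{l:moves}(1). Hence
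\[
\phi(u/q^{2i})=\phi(u)-\sum_{j=1}^i\beta(u/q^{2j})
\]
does not depend on $u$. If $q$ is the $h$-th power of a prime, then Proposition \ref{p:chain} applies to that prime with $H=2hM$.
\end{proof}

\section{A single denominator}\label{s:single}
Corollary \ref{c:constant} uses all powers of $p$ at once. The following identity recovers the small powers of $p$ from one large power. It is a homological relative of the folding lemma for continued fractions \cite{MendesFrance}.

\begin{lem}\label{l:fold}
Let $M,w\geq1$, let $n\geq2i\geq0$, and let $t$ be an integer with $t\equiv p^n\pmod{Mw}$. Then for all $s\in Mw^2p^{-i}\ZZ$ we have
\[
\left\{\frac w{p^n},\ s+\frac w{p^n}\right\}=\{U_{t/w}\,s,\ s\}\qquad\text{in }\cH(M).
\]
\end{lem}
\begin{proof}
Put $y=p^n/w$, $z=t/w$ and $g=U_z$, and consider
\[
\gamma=T_sU_yT_{-s}\,g^{-1}=\twomat{1+sy+s^2yz}{-s^2y}{y-z+syz}{1-sy}.
\]
Write $s=Mw^2b/p^i$. The numbers
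\begin{align*}
sy&=Mwbp^{n-i},& syz&=Mbtp^{n-i},\\
s^2y&=M^2w^3b^2p^{n-2i},& s^2yz&=M^2w^2b^2tp^{n-2i}
\end{align*}
lie in $M\ZZ$, and so does $y-z$. Thus $\gamma\in\Gamma(M)$. The matrix $T_sU_yT_{-s}$ fixes $s$ and sends $\infty$ to $s+w/p^n$. Hence $\gamma$ sends $gs$ to $s$, and $g\infty$ to $s+w/p^n$. Computing the period of $\gamma$ at these two points gives
\[
\{g\infty,\ s+w/p^n\}=\{gs,s\}.
\]
For $s=0$ this says that $\{g\infty,w/p^n\}=0$. The lemma follows by subtraction.
\end{proof}

\begin{thm}\label{t:single}
Let $p$ be a prime and let $M,Q\geq1$. There is an integer $n_0=n_0(p,M,Q)$ with the following property. Let $\phi$ be a symbol of level $M$ with values in any abelian group. If for some $n\geq n_0$ the function $a\mapsto\phi(a/p^n)$ is constant on some residue class modulo $Q$, then $\phi$ is invariant under $\Gamma(M)$.
\end{thm}
\begin{proof}
There are finitely many residue classes, so it is enough to treat one of them, say $a_0+Q\ZZ$ with $a_0\geq1$. Choose a prime $q\neq p$ with $q\equiv1\pmod{QM^2}$, and put
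\[
w=a_0q,\qquad B=QMw^2.
\]
Thus $w\equiv a_0\pmod Q$. Let $\mathcal T$ be a finite set of powers of $p$ which represents all the residues of powers of $p$ modulo $Mw$.

For $t\in\mathcal T$, let $R_t\subseteq\cH(M)$ be the subgroup generated by the elements $\{U_{t/w}s,s\}$ with $s\in B\ZZ[1/p]$. We claim that $R_t$ contains $\{r,\gamma r\}$ for all $\gamma\in\Gamma(M)$ and all $r$.

Let $\phi_t$ be the universal symbol of Example \ref{ex:universal}, taken modulo $R_t$. The symbol $\phi_t-\phi_t\circ U_{t/w}$ vanishes on $B\ZZ[1/p]$. By Corollary \ref{c:constant} it is a boundary symbol, which means that $U_{t/w}\in\Stab[\phi_t]$. The rational numbers $y$ with $U_y\in\Stab[\phi_t]$ form a group. This group contains $M$ and $a_0M\cdot t/w=Mt/q$. Since $t$ is prime to $q$, it contains $M/q$. On the other hand, $x=(q-1)/M$ is a multiple of $M$, so $T_x\in\Stab[\phi_t]$. As $x\cdot M/q=1-1/q$, Corollary \ref{c:ihara} shows that $\phi_t$ is a boundary symbol. By Lemma \ref{l:moves}(2) it is invariant under $\Gamma(M)$, and this is the claim.

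Since $\cH(M)$ is a finitely generated abelian group, so is each $R_t$. Hence there is $i\geq0$ such that every $R_t$ is generated by the elements $\{U_{t/w}s,s\}$ with $s\in Bp^{-i}\ZZ$. Put $n_0=2i$. Given $n\geq n_0$, choose $t\in\mathcal T$ with $t\equiv p^n\pmod{Mw}$. By Lemma \ref{l:fold}, the group $R_t$ is generated by the elements
\[
\left\{\frac w{p^n},\ \frac{w+sp^n}{p^n}\right\},\qquad s\in Bp^{-i}\ZZ.
\]
Both numerators are integers congruent to $a_0$ modulo $Q$. So if $\phi(a/p^n)$ is constant on this class, then the homomorphism on $\cH(M)$ defined by $\phi$ kills $R_t$. By the claim, all periods of $\phi$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:homology}]
Let $A$ be the quotient of $H_1(X(M),\mathrm{cusps};\ZZ)$ by the subgroup in the statement, and let $\phi(r)\in A$ be the class of the path from $\infty$ to $r$. This is a symbol of level $M$. For $n\geq n_0$ its periods vanish, by Theorem \ref{t:single}. The paths from $\infty$ to $\gamma\infty$ with $\gamma\in\Gamma(M)$ generate $H_1(X(M),\ZZ)$, so this group maps to zero in $A$.
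\end{proof}

\section{Twisted $L$-values}\label{s:lvalues}
Write $\ZZ_p^\times=\Delta\times(1+\bp\ZZ_p)$, where $\Delta$ is the torsion subgroup. A character of $p$-power conductor is \emph{tame} if it is trivial on $1+\bp\ZZ_p$, and \emph{wild} if it is trivial on $\Delta$. Throughout this section $\ell$ is a prime such that
\begin{equation}\label{eq:ell}
\ell\neq p\quad\text{and}\quad\ell\nmid\#(\Delta/\{\pm1\}).
\end{equation}
For $p=2$ and $p=3$ we have $\Delta=\{\pm1\}$. In these cases the second condition is empty, and there is exactly one tame character of each parity.

Let $F$ be a finite extension of $\QQ_\ell$ which contains $\mu_{\bp}$ and $\mu_{p-1}$. Let $\cO$ be its ring of integers and $\fm$ its maximal ideal, and let $p^m$ be the number of $p$-power roots of unity in $F$. Characters take their values in $\overline F$.

\begin{dfn}
A symbol $\phi$ with values in an $\cO$-module $A$ is a \emph{Hecke symbol of sign $\pm$} if $\phi(r+1)=\phi(r)$ and $\phi(-r)=\pm\phi(r)$, and if there are $\alpha,\beta\in\cO$ such that
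\begin{equation}\label{eq:hecke}
\sum_{b=0}^{p-1}\phi(r+b/p)=\alpha\phi(pr)+\beta\phi(p^2r)
\end{equation}
for all $r$. For a character $\chi$ of conductor $p^n>2$ with $\chi(-1)=\pm1$, put
\[
\Lambda(\phi,\chi)=\sum_{a\in(\ZZ/p^n\ZZ)^\times/\{\pm1\}}\bar\chi(a)\,\phi(a/p^n)\ \in\ \cO[\chi]\otimes_\cO A.
\]
\end{dfn}

The trace argument in the next proof is Washington's \cite{Washington}.

\begin{prop}\label{p:criterion}
There is an integer $n_1=n_1(p,M,m)$ with the following property. Let $\phi$ be a Hecke symbol of level $M$ and sign $\pm$, and let $\psi$ be a wild character of conductor $p^n$ with $n\geq n_1$. Then $\phi$ is a boundary symbol if and only if $\Lambda(\phi,\omega\psi)=0$ for all tame $\omega$ with $\omega(-1)=\pm1$.
\end{prop}
\begin{proof}
Take $n_1$ to be the largest of $2m+2$, $\ord_p(M)+1$ and $n_0(p,Mp^{2m},p^m)$. For $a\in\ZZ_p^\times$ put
\[
S(a)=\sum_{x\in(1+\bp\ZZ_p)/(1+p^n\ZZ_p)}\bar\psi(x)\,\phi(ax/p^n).
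\]
Then $S(-a)=\pm S(a)$, $S(ax)=\psi(x)S(a)$ for $x\in1+\bp\ZZ_p$, and
\[
\Lambda(\phi,\omega\psi)=\sum_{\eta\in\Delta/\{\pm1\}}\bar\omega(\eta)S(\eta).
\]
By \eqref{eq:ell} we can apply Fourier inversion. Thus all the sums $\Lambda(\phi,\omega\psi)$ vanish if and only if $S(a)=0$ for all $a$.

Suppose that $\phi$ is a boundary symbol. By Lemma \ref{l:moves}(2) and periodicity it is invariant under $\Gamma_1(M)$. Hence for $a$ prime to $p$, the value $\phi(a/p^n)$ depends only on $a$ modulo $p^{n-1}$. As $\psi$ is nontrivial on $1+p^{n-1}\ZZ_p$, we get $S(a)=0$.

Conversely, suppose that $S(a)=0$ for all $a$. Since $\mu_\bp\subset F$, the degree $[F(\psi):F]$ is a power of $p$, and a $p$-power root of unity in $F(\psi)$ has trace zero to $F$ unless it lies in $F$. We have $\psi(x)\in F$ exactly when $x\in1+p^{n-m}\ZZ_p$. Since $n\geq2m$, there is a primitive $p^m$-th root of unity $\zeta$ such that $\bar\psi(1+bp^{n-m})=\zeta^b$. Multiplication by $p$ is invertible on $A$, so taking the trace of $S(a)$ gives
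\begin{equation}\label{eq:trace}
\sum_{b\bmod p^m}\zeta^b\,\phi\left(\frac a{p^n}+\frac{ab}{p^m}\right)=0\qquad\text{for all $a$ prime to $p$.}
\end{equation}

For a primitive $p^m$-th root of unity $\xi$, define
\[
\phi_\xi(r)=\sum_{b\bmod p^m}\xi^b\,\phi(r+b/p^m).
\]
This is a symbol of level $Mp^{2m}$. Choose $a_0$ with $\xi^{a_0}=\zeta$. For $a\equiv a_0\pmod{p^m}$, the left side of \eqref{eq:trace} is $\phi_\xi(a/p^n)$. By Theorem \ref{t:single}, each $\phi_\xi$ is therefore a boundary symbol. So is
\[
p^{1-m}\sum_\xi\phi_\xi=p\phi-\sum_{b=0}^{p-1}\phi\circ T_{b/p}.
\]
Combining this with \eqref{eq:hecke}, we find that
\[
p[\phi]=\alpha[\phi\circ D_p]+\beta[\phi\circ D_{p^2}].
\]
We have $D_pT_{x/p}=T_xD_p$ and $D_{p^2}T_{x/p}=T_x^pD_{p^2}$. So if $T_x\in\Stab[\phi]$, then $T_{x/p}\in\Stab[\phi]$. Starting from $T_1$, we see that $T_x\in\Stab[\phi]$ for all $x\in\ZZ[1/p]$. Let $q>1$ be a power of $p$ which is congruent to $1$ modulo the prime-to-$p$ part of $M$. Then Corollary \ref{c:ihara} applies with $y=M$ and $x=(1-1/q)/M\in\ZZ[1/p]$. Hence $\phi$ is a boundary symbol.
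\end{proof}

Now let $f=\sum a_ne(nz)\in S_2(\Gamma_1(N))$ be a newform, with character $\varepsilon$ modulo $N$ and coefficient field $K$. Put
\[
I(r)=2\pi i\int_{i\infty}^rf(z)\,dz,\qquad I^\pm(r)=I(r)\pm I(-r).
\]
For $\gamma\in\Gamma_1(N)$, the period $I^\pm(\gamma r)-I^\pm(r)$ is independent of $r$. For each sign these periods form a nonzero finitely generated group. By \cite{Manin1} and \cite{Shimura} there are $\Omega^\pm\in\CC^\times$ such that $I^\pm/\Omega^\pm$ takes its values in $K$.

\begin{dfn}\label{d:periods}
The numbers $\Omega^\pm$ are \emph{normalized at $v$} if, for each sign, the least valuation of a period of $I^\pm/\Omega^\pm$ on $\Gamma_1(N)$ is zero.
\end{dfn}

This can be arranged by scaling $\Omega^\pm$ by elements of $K^\times$. Any fixed choice of $\Omega^\pm$ is normalized at every $v$ above all but finitely many $\ell$. We use $v$ to embed $\overline\QQ$ in $\overline\QQ_\ell$, and we take for $F$ the field generated over $\QQ_\ell$ by $K$, $\mu_\bp$ and $\mu_{p-1}$.

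\begin{thm}\label{t:lvalues}
Let $p$ be any prime, let $\ell$ satisfy \eqref{eq:ell}, and let $\Omega^\pm$ be normalized at $v$. Fix a sign, and let $\psi$ be a wild character of conductor $p^n$ with $n\geq n_1(p,N,m)$. Then $v(\cL(f,\omega\psi))\geq0$ for all tame $\omega$ of that sign, and equality holds for at least one of them.
\end{thm}
\begin{proof}
Put $\phi=I^\pm/\Omega^\pm$. The identity $a_{pn}=a_pa_n-\varepsilon(p)pa_{n/p}$ gives
\[
\sum_{b=0}^{p-1}I(r+b/p)=a_pI(pr)-\varepsilon(p)I(p^2r).
\]
Hence $\phi$ is a Hecke symbol of level $N$ with values in $F$. For $\chi$ of conductor $p^n$, Birch's formula
\[
\sum_{a\bmod p^n}\bar\chi(a)I(a/p^n)=\tau(\bar\chi)L(f,\chi,1)
\]
shows that $\Lambda(\phi,\chi)=\cL(f,\chi)$ if $\chi(-1)=\pm1$.

The image of $\phi$ in $F/\cO$ is invariant under $\Gamma_1(N)$. By Proposition \ref{p:criterion}, all the values $\cL(f,\omega\psi)$ are integral. The image of $\phi$ in $F/\fm$ is invariant under $T_1$ but not under $\Gamma_1(N)$. By Lemma \ref{l:moves}(2) it is not a boundary symbol. By Proposition \ref{p:criterion} again, one of the values $\cL(f,\omega\psi)$ is not in $\fm\cO[\psi]$. This is the maximal ideal of $\cO[\psi]$, because $F(\psi)/F$ is unramified.
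\end{proof}

For $p\in\{2,3\}$ there is only one $\omega$ of each sign, so Theorem \ref{t:main} follows. Since $n_1$ depends on $\ell$ only through $m$, we also obtain an analogue of Horie's results on class numbers \cite{Horie}.

\begin{cor}
Let $p\in\{2,3\}$, and fix $f$ and $\Omega^\pm$. For all primes $\ell$ in a set of density one, every nonzero value $\cL(f,\chi)$ with $\chi$ of $p$-power conductor is a unit at every place above $\ell$.
\end{cor}
\begin{proof}
Fix $b\geq1$, and consider the primes $\ell>3$ with $\ord_p(\ell^2-1)\leq b$. The residue degree $d$ of $F$ is at most $2[K:\QQ]$, and
\[
m\leq\ord_p(\ell^{2d}-1)=\ord_p(\ell^2-1)+\ord_p(d).
\]
So $m$ is bounded on this set of primes. Discard the finitely many $\ell$ above which $\Omega^\pm$ are not normalized. By Theorem \ref{t:lvalues} there is then one finite set of characters outside which $\cL(f,\chi)$ is a unit above each remaining $\ell$. The nonzero values at these finitely many characters exclude only finitely many more primes. Finally, the density of the primes with $\ord_p(\ell^2-1)>b$ tends to zero as $b\to\infty$.
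\end{proof}

\section{Selmer groups}\label{s:selmer}
The passage from $L$-values to Selmer groups is a standard application of the work of Kato \cite{Kato} and Rubin \cite{Rubin}. What has to be checked is that the auxiliary factors in their formulas are units for almost all $\chi$.

\begin{lem}\label{l:units}
Let $c>1$ be an integer prime to $p$, and let $P\in\ZZ[X]$ be nonzero modulo $\ell$. Then $v(P(\chi(c)))=0$ for all but finitely many $\chi$ of $p$-power conductor.
\end{lem}
\begin{proof}
The integer $c$ generates an open subgroup of $\ZZ_p^\times$ topologically, so the order of $\chi(c)$ tends to infinity with the conductor of $\chi$. The $p$-part of this order is unchanged by reduction modulo $v$, and $P$ has only finitely many roots modulo $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:selmer}]
Let $f$ be the newform of $E$, let $N$ be its level, and put $K_n=\QQ(\mu_{p^n})$. The degree of $K_n$ is prime to $\ell$. After extension of scalars, $\Sel_{\ell^\infty}(E/K_n)$ is therefore the direct sum of the Bloch--Kato Selmer groups $\Sel(\QQ,E[\ell^\infty]\otimes\bar\chi)$ over the characters $\chi$ of $\Gal(K_n/\QQ)$. This decomposition is compatible with restriction, and it passes to the quotient, which is the $\ell$-primary Tate--Shafarevich group. So it is enough to prove that these summands vanish for all but finitely many $\chi$.

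Let $\chi$ have conductor $p^n$ and sign $\pm$, and let $T=T_\ell E\otimes\chi$, a free module of rank two over $\ZZ_\ell[\chi]$. The image of $\Gal(\overline\QQ/\QQ^{\mathrm{ab}})$ in $\Aut(T_\ell E)$ is $\SL_2(\ZZ_\ell)$, by \cite[IV.3.4]{Serre68}. It acts irreducibly on $T/\ell T$, and it contains a transvection and the scalar $-1$. Thus the hypothesis $\mathrm{Hyp}(\QQ,T)$ of \cite{Rubin} holds, and the error terms $\mathfrak n_W$ and $\mathfrak n_W^*$ defined there are zero. In this situation \cite[Theorem 2.2.10]{Rubin} says the following: if the bottom class of an Euler system for $T$ generates
\[
H^1_s(\QQ_\ell,T)=H^1(\QQ_\ell,T)/H^1_f(\QQ_\ell,T),
\]
then $\Sel(\QQ,E[\ell^\infty]\otimes\bar\chi)=0$.

Let $\omega_E$ be a N\'eron differential. The curve $E$ has no rational $\ell$-isogeny, and its Manin constant is prime to $\ell$ by \cite[Corollary 4.1]{Mazur}. We may therefore take for $\Omega^\pm$ the real and imaginary periods of $\omega_E$. Fix an integer $c>1$ with $c\equiv1\pmod{6Np\ell}$. Kato constructs an Euler system for $T_\ell E$ whose classes $z_n\in H^1(K_n,T_\ell E)$ satisfy $\exp^*(z_n)=x_n\omega_E$, where $x_n\in K_n$ and
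\begin{equation}\label{eq:kato}
\sum_{\sigma\in\Gal(K_n/\QQ)}\chi(\sigma)\sigma(x_n)=u\,(c-\bar\chi(c))^2\,\frac{L_{N\ell}(f,\chi,1)}{\Omega^\pm}.
\end{equation}
Here $v(u)=0$, and $L_{N\ell}$ omits the Euler factors at the primes dividing $N\ell$. See Proposition 8.12 and Theorems 6.6 and 9.7 of \cite{Kato}, with both auxiliary integers equal to $c$. Those classes depend on a matrix in $\SL_2(\ZZ)$, and $u$ is a unit for a suitable matrix depending only on the sign. Indeed, the associated modular symbols generate a Galois stable lattice, and every such lattice is a multiple of $T_\ell E$ because $E[\ell]$ is irreducible. By \cite[\S2.4]{Rubin}, twisting gives an Euler system for $T$ whose bottom class corresponds to $\sum\chi(\sigma)\sigma z_n$.

We apply Lemma \ref{l:units} at $c$, at the primes $q\neq p$ that divide $N$, and at $\ell$. For all but finitely many $\chi$, the numbers
\[
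c-\chi(c),\qquad q-a_q\chi(q),\qquad\ell-a_\ell\chi(\ell)+\chi(\ell)^2
\]
are units, and the same is true with $\bar\chi$ in place of $\chi$. The Gauss sum is a unit too. By Theorem \ref{t:main}, the right side of \eqref{eq:kato} is then $\ell^{-1}$ times a unit for all but finitely many $\chi$.

It remains to compute the local group. Let $R=\ZZ[\mu_{p^n}]\otimes\ZZ_\ell$, a product of unramified extensions of $\ZZ_\ell$. By \cite[\S3]{BlochKato}, the map $\exp^*$ identifies $H^1_s(R\otimes\QQ,T_\ell E)$ with the dual, under the trace form, of the lattice $\log_{\omega_E}(E(R))\subset R\otimes\QQ$. The logarithm maps the formal group onto $\ell R$. The Frobenius at $\ell$ satisfies $X^2-a_\ell X+\ell=0$ on $E(R/\ell R)$. So for the characters just described, the $\ell$-part of this finite group has no $\chi$-component and no $\bar\chi$-component. Hence $\exp^*$ identifies $H^1_s(\QQ_\ell,T)$ with the corresponding component of $\ell^{-1}R\otimes\ZZ_\ell[\chi]$, which is generated by $\ell^{-1}\tau(\chi)$. By \eqref{eq:kato} the bottom class is a generator, and Rubin's theorem applies.
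\end{proof}

\section{Higher weight and larger primes}\label{s:further}
Proposition \ref{p:criterion} allows $\ell$ to divide the level, so it also applies in higher weight. Here we state the result in a form that does not depend on a normalization of the periods.

Let $f\in S_k(\Gamma_1(N))$ be a newform with $k\geq2$, and fix $0\leq j\leq k-2$. For polynomials $P$ of degree at most $k-2$, put
\[
J(r,P)=2\pi i\int_{i\infty}^rf(z)P(z)\,dz,\qquad J^\pm(r,P)=J(r,P)\pm(-1)^jJ(-r,P(-z)).
\]
By \cite{Manin2} and \cite{Shimura} there are $\Omega^\pm\in\CC^\times$ such that $J^\pm(r,P)/\Omega^\pm$ is an integer of the coefficient field $K$ for all $r$ and all $P$ with integer coefficients. For $\chi$ of conductor $p^n>2$ and sign $\pm$, the Mellin transform gives
\begin{align*}
\cL_j(f,\chi)&:=\frac{i^jj!\,\tau(\bar\chi)L(f,\chi,j+1)}{(2\pi)^j\,\Omega^\pm}\\
&\phantom{:}=\frac1{\Omega^\pm}\sum_{a\in(\ZZ/p^n\ZZ)^\times/\{\pm1\}}\bar\chi(a)\,J^\pm\bigl(a/p^n,(z-a/p^n)^j\bigr).
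\end{align*}

\begin{thm}
Let $p\in\{2,3\}$, let $\ell\neq p$, and fix a sign. Then $v(\cL_j(f,\chi))$ takes one and the same finite value for all but finitely many $\chi$ of $p$-power conductor with that sign.
\end{thm}
\begin{proof}
Let $F$ be generated over $\QQ_\ell$ by $K$ and $\mu_\bp$. For $b\geq1$ define
\[
\phi_b(r)=J^\pm(\ell^br,z^j)/\Omega^\pm\ \bmod\ \ell^b\cO.
\]
For $\gamma\in\Gamma_1(N)$ we have
\[
J^\pm(\gamma r,P)-J^\pm(\gamma s,P)=J^\pm(r,P|_{2-k}\gamma)-J^\pm(s,P|_{2-k}\gamma),
\]
and $\Gamma(\ell^b)$ acts trivially on polynomials modulo $\ell^b$. So $\phi_b$ is a symbol of level $N\ell^{2b}$. It has period one and sign $\pm$. Integrating the identity
\[
\sum_{t=0}^{p-1}f(z+\ell^bt/p)=pa_pf(pz)-\varepsilon(p)p^kf(p^2z)
\]
against $z^j$ shows that $\phi_b$ satisfies \eqref{eq:hecke}, with $\alpha=p^{-j}a_p$ and $\beta=-\varepsilon(p)p^{k-2-2j}$. Replacing $a$ by $\ell^ba$ in the formula for $\cL_j$ gives
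\[
\cL_j(f,\chi)\equiv\bar\chi(\ell^b)\Lambda(\phi_b,\chi)\pmod{\ell^b}.
\]

Suppose that every $\phi_b$ is a boundary symbol. The first implication in the proof of Proposition \ref{p:criterion} needs only $n\geq\max(3,\ord_p(N)+1)$, which does not depend on $b$. It would follow that $L(f,\chi,j+1)=0$ for all $\chi$ of the given sign and large conductor. This contradicts \cite{Rohrlich2} at the center. At the other critical points it contradicts the nonvanishing theorem of \cite{JacquetShalika}, together with the functional equation.

So some $\phi_b$ is not a boundary symbol. Let $c\geq0$ be maximal such that $\fm^c\supseteq\ell^b\cO$ and $\phi_b$ is a boundary symbol modulo $\fm^c$. Then $\fm^{c+1}\supseteq\ell^b\cO$. Apply Proposition \ref{p:criterion} to $\phi_b$ modulo $\fm^c$ and modulo $\fm^{c+1}$. It shows that $\cL_j(f,\chi)$ generates $\fm^c\cO[\chi]$ for all $\chi$ of the given sign and large conductor.
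\end{proof}

We end by returning to weight two and $p\geq5$. Theorem \ref{t:lvalues} shows that for large $n$, a proportion at least $2/(p-1)$ of the characters of conductor $p^n$ give units. Galois conjugation sometimes gives more.

\begin{ex}
Let $f$ have rational coefficients, let $p=5$, and let $\ell\equiv11\pmod{20}$. Then $\QQ_\ell(\mu_{5^\infty})$ is a pro-$5$ extension of $\QQ_\ell$, so it does not contain $\sqrt{-1}$. An automorphism of $\overline\QQ_\ell$ therefore fixes every wild character and exchanges the two odd tame characters. By Theorem \ref{t:lvalues}, $\cL(f,\chi)$ is a unit for all but finitely many odd $\chi$ of $5$-power conductor.
\end{ex}

In general, if only the single value $\cL(f,\omega\psi)$ vanishes modulo $v$, then the trace argument replaces \eqref{eq:trace} by the congruence
\[
\sum_{\eta\in\Delta/\{\pm1\}}\bar\omega(\eta)\sum_{b\bmod p^m}\zeta^b\,\phi\left(\frac{a\eta}{p^n}+\frac{a\eta b}{p^m}\right)\equiv0\pmod\fm.
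\]
Lemma \ref{l:fold} controls the term with $\eta=1$ when $a$ is $p$-adically close to a fixed integer. For $\eta\neq\pm1$ the numerator $a\eta$ is then close to an irrational number, and the lemma does not apply. Separating these terms is what is needed to prove Theorem \ref{t:main} for $p\geq5$, and we leave it open.

\end{document}
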